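\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\dto}{\boldsymbol{\delta}^2_1}
\newcommand{\conc}{{}^\frown}
\newcommand{\rest}{\restriction}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tr}{\mathrm{Tr}}
\renewcommand{\models}{\vDash}
\def\k{\kappa}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}

\begin{document}

\title{Club generators and countable partition relations}
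\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that under $\AD+V=L(\bR)$ every uncountable regular cardinal $\k<\Theta$ satisfies $\k\rightarrow(\k)^\a$ for every countable ordinal $\a$. This strengthens Steel's theorem that these cardinals are measurable. For the proof we introduce club generators (see Definition~\ref{generator}), a combinatorial counterpart of Sargsyan's generic generators, and use the ordinal definability of limits to produce them for all countable exponents.
\end{abstract}

\maketitle

The study of cardinals under the Axiom of Determinacy began with the discovery that $\omega_1$ and $\omega_2$ behave like very large cardinals. Its long-term aim is to understand equally well every cardinal below $\Theta$, the least nonzero ordinal that is not a surjective image of $\bR$.

Partition relations with infinite exponent are central to the subject. Recall that $\k\rightarrow(\k)^\a_\lambda$ says that for every coloring of the increasing $\a$-sequences from $\k$ with $\lambda$ colors, there is an unbounded $H\subseteq\k$ all of whose increasing $\a$-sequences have the same color. The subscript is omitted when $\lambda=2$. For infinite $\a$ these relations contradict the Axiom of Choice. Under $\AD$ they supply the measures from which the cardinal structure is computed. There are two general methods for finding combinatorial structure below $\Theta$.\\

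\textbf{The classical approach}\\

The first method is Martin's. One codes sequences of ordinals by reals, plays a game on the codes, and obtains a homogeneous set by applying a boundedness theorem to a winning strategy. Martin proved $\omega_1\rightarrow(\omega_1)^{\omega_1}$ in this way. By work of Martin and Kunen, every projective ordinal has the partition property for all countable exponents (see \cite{Ke78}). Kechris, Kleinberg, Moschovakis and Woodin showed in \cite{KKMW} that $\Theta$ is a limit of cardinals satisfying $\k\rightarrow(\k)^\k$.

The method needs the codes of each ordinal to form a set simple enough for boundedness to apply, and this ties it to particular cardinals. Other regular cardinals, such as $\omega_2$ and $\aleph_{\omega\cdot 2+1}$, inherit partition properties once they are identified as ultrapowers of strong partition cardinals. Such identifications are part of Jackson's analysis of measures, which has been carried out only for an initial segment of the cardinals below $\Theta$ (see \cite{Ja10}).\\

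\textbf{The inner model theoretic approach}\\

The second method, the analysis of $\HOD$ as a direct limit of mice, reaches all cardinals below $\Theta$. Its first application is the following theorem. Throughout the paper, a \textit{club} in $\k$ is an unbounded subset of $\k$ that is closed under suprema of increasing $\omega$-sequences.

\begin{theorem}[Steel; see \cite{St95} and {\cite[Theorems 8.26 and 8.27]{OIMT}}]\label{steel}
Assume $\AD+V=L(\bR)$, and let $\k<\Theta$ be an uncountable regular cardinal.
\begin{enumerate}
\item The filter generated by the clubs is a normal $\k$-complete ultrafilter on $\k$.
\item Every wellorderable family of subsets of $\k$ has cardinality at most $\k$.
\end{enumerate}
\end{theorem}

The same analysis shows that every uncountable cardinal below $\Theta$ is J\'onsson (see \cite{JKSW}), and it yields compactness and Berkeley properties of particular cardinals (see \cite{Ne07}, \cite{SaBecker} and \cite{BlSa}). Neeman used it in \cite{Ne07} to construct ultrafilters on countable sequences of countable ordinals and of countable sets of ordinals.

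At the cardinals covered by the classical approach, clause 1 of Theorem~\ref{steel} is a weak consequence of a partition relation: Kleinberg derived it from $\k\rightarrow(\k)^{\omega+\omega}$ (see \cite{Kl77}). This raises the following question. To our knowledge it has been open even for $\a=\omega$.

\begin{question}\label{question}
Assume $\AD+V=L(\bR)$. Does every uncountable regular $\k<\Theta$ satisfy $\k\rightarrow(\k)^\a$ for all $\a<\omega_1$?
\end{question}

\textbf{The goal of the paper}\\

We answer Question~\ref{question} positively, and the homogeneous sets we find are clubs.

\begin{definition}
For a set of ordinals $A$ and $\a\geq 1$, $[A]^\a$ is the set of $f:\a\rightarrow A$ such that $f(\xi)>\sup\{f(\xi'):\xi'<\xi\}$ whenever $0<\xi<\a$. We write $\sup f$ for the supremum of the range of $f$, and we identify $[A]^1$ with $A$.
\end{definition}

\begin{theorem}\label{main}
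Assume $\AD+V=L(\bR)$. Suppose $\k<\Theta$ is an uncountable regular cardinal and $\lambda<\k$.
\begin{enumerate}
\item If $1\leq\a<\omega_1$ and $c:[\k]^\a\rightarrow\lambda$, then there is a club $C\subseteq\k$ such that $c$ is constant on $[C]^\a$.
\item If $\k>\omega_1$ and $c:\bigcup_{1\leq\a<\omega_1}[\k]^\a\rightarrow\lambda$, then there is a single club $C\subseteq\k$ such that $c$ is constant on each $[C]^\a$.
\end{enumerate}
\end{theorem}

If $H$ is the set of members of a club $C$ that are not limit points of $C$, then every increasing $\a$-sequence from $H$ is in $[C]^\a$. Also, measurability and $\k\rightarrow(\k)^2$ each imply regularity in $\mathsf{ZF}$. Hence we get the following.

\begin{corollary}
Assume $\AD+V=L(\bR)$. For an uncountable cardinal $\k<\Theta$ the following are equivalent: $\k$ is regular; $\k$ is measurable; $\k\rightarrow(\k)^\a_\lambda$ for all $1\leq\a<\omega_1$ and $\lambda<\k$.
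\end{corollary}

The proof resembles an argument in Sargsyan's \cite{GG}. There, a pointclass that no countable mouse generates is generated by a mouse of height $\omega_1$, which lives outside the model under study although its proper initial segments lie inside. If the direct limit does not depend on the generator then it is ordinal definable, and this definability can be pulled back to compute the powerset of a bounded part of the generator (see \cite[Definitions 2.1 and 5.1, Theorem 5.4]{GG}).

We work with the $\OD_z$ sets of countable sequences, where $z$ is a real. Our generator is a club, and it is never $\OD_z$. Our limits are limits along measures, for which independence is provable (Lemma~\ref{independence}). Pulling it back, we show that certain sets that seem to need new parameters are computed, on the bounded parts of the generator, by $\OD_z$ sets (Claims~\ref{sections} and~\ref{representation}). We do not iterate any mice ourselves. Inner model theory enters only through Theorem~\ref{steel}.\\

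\textbf{Attributions.} The closure operation in Section~\ref{limits} is the one behind the Prikry property \cite{Pr70}. Deriving a Ramsey property from an infinitary code goes back to Mathias \cite{Ma77}. Theorem~\ref{codes} is a special case of work of Ikegami and Trang \cite{IT}; we include a proof, which uses Woodin's technique of taking ultraproducts of Vop\v{e}nka algebras. The averaging argument in Section~\ref{production} is in the style of the Kechris--Woodin theory of generic codes (see \cite{Ja10}).

\section{The segment below $\dto$}

From now on we work in $\mathsf{ZF}+\AD+V=L(\bR)$. Then $\mathsf{DC}$ holds by \cite{Ke84}, and any countably many sets are ordinal definable from a single real. By $\mathsf{DC}$, the ultrapower of the ordinals by any countably complete ultrafilter is wellfounded. The word ``least'', applied to $\OD_z$ sets, refers to the canonical wellorder of $\OD_z$.

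\begin{definition}
The $\a$-\textbf{codes} are generated from the atomic codes $(\xi,\zeta)$, where $\xi<\a$ and $\zeta$ is an ordinal, by negation and by disjunctions indexed by ordinals. For a function $f$ from $\a$ to the ordinals we set $f\models(\xi,\zeta)$ if $f(\xi)=\zeta$, and we interpret the connectives as usual. We say $\Phi$ is a \textbf{code for} $X\subseteq\k^\a$ if $X=\{f\in\k^\a:f\models\Phi\}$.
\end{definition}

Every code has an ordinal rank, and every subcode of an $\OD_z$ code is $\OD_z$. For $\k=\a=\omega$ these are the usual $\infty$-Borel codes. Just as for reals, if $S$ is a set of ordinals and $\psi$ is a formula with ordinal parameters, then $\{f\in\k^\omega:L[S,f]\models\psi(S,f)\}$ has a code that is uniformly definable from $S$ and ordinals.\footnote{Choose $\theta$ such that $L_\theta[S,f]$ reflects $\psi$ for all $f\in\k^\omega$, and write out the truth definition of $L_\theta[S,f]$.}

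We use the Coding Lemma (see \cite{Mo09}) and the following three facts. Here $\dto$ is the supremum of the lengths of the $\boldsymbol{\Delta}^2_1$ prewellorders.

\begin{theorem}\label{known}\
\begin{enumerate}
\item {\rm (Woodin; see \cite{CK})} For every real $z$, every $\OD_z$ set of reals has an $\OD_z$ code.
\item {\rm (Martin--Steel \cite{MS83})} There is an $\OD$ tree $T$ on $\omega\times\dto$ such that, letting $\|x\|$ be the first entry of the leftmost branch of $T_x$, the map $x\mapsto\|x\|$ takes $p[T]$ onto $\dto$.\footnote{Take the tree of a regular $\Sigma^2_1$-scale on a universal $\Sigma^2_1$ set.}
\item {\rm (Solovay; see \cite{KW})} If a sentence holds in $(V_{\omega+1},\in,A)$ for some $A\subseteq\bR$, then it holds for some $A\in\boldsymbol{\Delta}^2_1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{codes}
Suppose $\k<\dto$, $z$ is a real, $\a$ is countable in $\HOD_z$, and $X\subseteq\k^\a$ is $\OD_z$. Then $X$ has an $\OD_z$ code.
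\end{theorem}

\begin{proof}
If $\a$ is finite, take the disjunction of the descriptions of the members of $X$. Otherwise we may re-index and assume $\a=\omega$.

View each real $x$ as a sequence of reals $(x_n:n<\omega)$. If every $x_n$ is in $p[T]$, set $f_x(n)=\|x_n\|$. Let $X^*$ be the set of $x$ such that $f_x$ is defined and belongs to $X$. Fix an $\OD_z$ set of ordinals $S$ that codes both $T$ and a code for $X^*$. Any inner model of $\mathsf{ZFC}$ containing $S$ and $x$ computes $f_x$, and decides whether $x\in X^*$, correctly.

For a Turing degree $d$, let $\mathbb{B}_d$ be the Vop\v{e}nka algebra for adding a real to $\HOD_S^{L[S,d]}$, as computed in $L[S,d]$. Let $S_d$ be the canonical set of ordinals coding $S$, $\mathbb{B}_d$ and the name for the generic real. Let $X_d$ be the set of $f\in\k^\omega$ such that
\begin{center}
$L[S_d,f]\models$ ``some poset of size $<\omega_1^V$ adds a real $x\in X^*$ with $f_x=f$''.
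\end{center}
Because $\omega_1^V$ is inaccessible in every inner model of $\mathsf{ZFC}$, such a poset has generics in $V$. Hence $X_d\subseteq X$.

Conversely, suppose $f\in X$. Choose $x$ with $f_x=f$, and let $d\geq_T x$. Then $x\in L[S_d][G]$ for some $L[S_d]$-generic $G\subseteq\mathbb{B}_d$, and $\mathbb{B}_d$ is countable in $V$. The model $L[S_d,f]$ lies between $L[S_d]$ and $L[S_d][G]$, so the latter is a generic extension of $L[S_d,f]$ by a quotient of $\mathbb{B}_d$. Hence $f\in X_d$. We have therefore obtained an $\OD_z$ function $d\mapsto\Phi_d$ into codes such that for all $f\in\k^\omega$,
\begin{center}
$f\in X$ if and only if $f\models\Phi_d$ for a cone of $d$.
\end{center}

It remains to take an ultraproduct by the Martin measure. Given a function $d\mapsto\Psi_d$ into codes, we define a code $\Psi^*$ by recursion on the ordinal represented by $d\mapsto\mathrm{rank}(\Psi_d)$. On a cone, all $\Psi_d$ have the same form.
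\begin{itemize}
\item If they are atomic, then $\Psi_d=(\xi,\zeta_d)$ on a cone for a fixed $\xi$. Let $\Psi^*=(\xi,\zeta)$ if $\zeta_d=\zeta$ on a cone. If there is no such $\zeta$, let $\Psi^*$ be the empty disjunction.
\item If they are negations, let $\Psi^*$ be the corresponding negation.
\item If $\Psi_d=\bigvee_{i<\theta_d}\Psi_{d,i}$, let $\Psi^*$ be the disjunction of the codes assigned to the functions $d\mapsto\Psi_{d,i(d)}$, indexed by the ordinals that the functions $d\mapsto i(d)<\theta_d$ represent.
\end{itemize}
By induction, $\Psi^*$ depends only on the values of $\Psi_d$ on a cone, and $f\models\Psi^*$ if and only if $f\models\Psi_d$ for a cone of $d$. (At a disjunction, let $i(d)$ be the first index of a true disjunct.) Thus $\Phi^*$ is an $\OD_z$ code for $X$.
\end{proof}

\begin{lemma}\label{reflection}
If clause 1 of Theorem~\ref{main} holds for all $\k<\dto$, then it holds for all $\k<\Theta$.
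\end{lemma}

\begin{proof}
A counterexample $(\k,\a,\lambda,c)$ can be coded by a prewellorder $\preceq$ of $\bR$ of length $\k$, reals coding $\a$ and $\lambda$, and a relation $R$ on the reals describing $c$. By the Coding Lemma, every subset of $\k\times\k$ is $\boldsymbol{\Sigma}^1_1(\preceq)$ in the codes. Therefore the statements that $\k$ is uncountable and regular, and that no club is homogeneous for $c$, are first order over $(V_{\omega+1},\in,\preceq,R)$. By clause 3 of Theorem~\ref{known} there is a counterexample in which $\preceq$ is $\boldsymbol{\Delta}^2_1$. Its length is less than $\dto$.
\end{proof}

\section{Club generators}

Until the end of Section~\ref{limits} we fix an uncountable regular $\k<\dto$. We let $U$ be the ultrafilter on $\k$ given by Theorem~\ref{steel}.

\begin{notation}
For $A\subseteq\k$ and $\g<\k$, let $[A]^\b_\g=\{s\in[A]^\b:\sup s\leq\g\}$. For a real $z$, let
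\begin{center}
$\Tr^\b_\g(A,z)=\{X\cap[A]^\b_\g: X\text{ is }\OD_z\}$.
\end{center}
We call $X\cap[A]^\b_\g$ the \textbf{trace} of $X$ on $[A]^\b_\g$. A set is \textbf{small} if it is wellorderable and has cardinality less than $\k$.
\end{notation}

In each counting argument below, all the sets involved are ordinal definable from one real. They are thus uniformly wellordered, and the regularity of $\k$ can be used as it is under choice. We also need the following standard consequence of measurability.

\begin{lemma}\label{small}
If $D$ and $E$ are small, then every wellorderable family of functions from $D$ to $E$ is small.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $(h_i:i<\k)$ of distinct such functions. By $\k$-completeness, $h_i(a)$ is constant on a set in $U$ for each $a\in D$. By $\k$-completeness again, so is $h_i$.
\end{proof}

\begin{definition}\label{generator}
Suppose $1\leq\b<\omega_1$ and $z$ is a real. A club $C\subseteq\k$ is a $\b$-\textbf{generator} for $z$ if
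\begin{itemize}
\item[(G1)] for every $\OD_z$ set $X$ there is $\eta<\k$ such that $[C\setminus\eta]^\b$ is contained in $X$ or disjoint from $X$, and
\item[(G2)] for every $\g<\k$, $\Tr^\b_\g(C,z)$ is small.
\end{itemize}
We say $\b$ is \textbf{generated} if every real has a $\b$-generator.
\end{definition}

\begin{remark}\normalfont
A club contained in a $\b$-generator for $z$ is again one. A $\b$-generator for $y$ is a $\b$-generator for every $z\in\OD_y$. A generator $C$ for $z$ is never $\OD_z$, since otherwise (G1) would fail for the set of $s$ such that $s(0)$ is a limit point of $C$.
\end{remark}

We let $\mu_\b$ be the filter on $[\k]^\b$ generated by the sets $[C]^\b$ with $C$ a club. It is ordinal definable and countably complete, and $\mu_1=U$.

\begin{lemma}\label{measure}
Suppose $\b$ is generated. Then $\mu_\b$ is a $\k$-complete ultrafilter. Moreover, it is normal: if $h(t)<t(0)$ for $\mu_\b$-almost all $t$, then $h$ is constant almost everywhere.
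\end{lemma}

\begin{proof}
Every set is $\OD_z$ for some $z$, so (G1) shows that $\mu_\b$ is an ultrafilter.

For normality, let $C$ be a $\b$-generator for a real from which $h$ is ordinal definable. We may assume $h(t)<t(0)$ for all $t\in[C]^\b$. Suppose no $h^{-1}(\xi)$ is in $\mu_\b$. By (G1), for each $\xi<\k$ there is a least $\eta_\xi<\k$ such that $h$ omits the value $\xi$ on $[C\setminus\eta_\xi]^\b$. Take $t\in[C]^\b$ such that $t(0)$ is closed under $\xi\mapsto\eta_\xi$, and set $\xi=h(t)$. Then $t\in[C\setminus\eta_\xi]^\b$, a contradiction.

Finally, $\k$-completeness follows from normality, because for each $\theta<\k$ we have $t(0)>\theta$ almost everywhere.
\end{proof}

\begin{lemma}\label{one}
The ordinal $1$ is generated.
\end{lemma}

\begin{proof}
Fix $z$. By clause 2 of Theorem~\ref{steel}, the $\OD_z$ members of $U$ can be listed in a sequence of length $\k$. Their diagonal intersection contains a club $C$, and $C$ satisfies (G1). Lemma~\ref{small} gives (G2).
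\end{proof}

\section{Independence of limits}

The next lemma plays the role that the Direct Limit Independence Hypothesis plays in \cite{GG}. Its point is that nothing is assumed about the definability of $F$. In our applications, $F$ is a choice of counterexamples that depends on a generator.

\begin{lemma}\label{independence}
Suppose $\mu$ is an ordinal definable countably complete ultrafilter on a set $I$, and $z$ is a real. For $F:I\rightarrow\OD_z$, let $[F]$ be the class of $F$ modulo equality $\mu$-almost everywhere.\footnote{We use Scott's trick to make $[F]$ a set.} Then the classes $[F]$ carry a wellorder definable from $z$ and $\mu$, and each $[F]$ is $\OD_z$.

Consequently, if a set is defined from $F$ and $\OD_z$ parameters, and the definition is unaffected by changing $F$ on a null set, then that set is $\OD_z$.
\end{lemma}

\begin{proof}
Put $[F]<[G]$ if $F(i)$ precedes $G(i)$ in the canonical wellorder of $\OD_z$ for almost all $i$. This is a set-like linear order, and it is wellfounded by $\mathsf{DC}$ and countable completeness. Hence $[F]$ is definable from $z$, $\mu$ and its position in this order.
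\end{proof}

\section{Computing traces: towards sums of exponents}

If $Y$ is an $\OD_z$ set of sequences and $t$ is a sequence, then the section $Y^t=\{s:s\conc t\in Y\}$ is in general only $\OD_{z,t}$. In this section we show that for typical $t$, its traces on a generator are traces of $\OD_z$ sets. This lets us add exponents.

\begin{theorem}\label{sums}
Suppose $\b$ and $\b'$ are generated and $z$ is a real. Then there is a $(\b+\b')$-generator $C$ for $z$ with the following additional property.
\begin{itemize}
\item[$(*)$] For every $\OD_z$ set $Y\subseteq[\k]^{\b+\b'}$ there is $\eta<\k$ such that whenever $s\in[C]^\b$, $t\in[C\setminus\eta]^{\b'}$ and $\sup s<t(0)$,
\begin{center}
$s\conc t\in Y$ if and only if $\{u:s\conc u\in Y\}\in\mu_{\b'}$.
\end{center}
\end{itemize}
\end{theorem}

\begin{proof}
By increasing $z$ we may assume that $\b+\b'$ is countable in $\HOD_z$. Then every $\OD_z$ subset of $[\k]^{\b+\b'}$ has an $\OD_z$ code, by Theorem~\ref{codes}. Let $C_0$ be a $\b$-generator for $z$, and set $\mathcal{T}_\g=\Tr^\b_\g(C_0,z)$. In this proof, ``almost all'' refers to $\mu_{\b'}$. For a $(\b+\b')$-code $\Phi$ and $t\in[\k]^{\b'}$, set $\Phi^t=\{s\in[\k]^\b:s\conc t\models\Phi\}$.

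\begin{claim}\label{sections}
Let $\g<\k$, and let $t\mapsto\Phi_t$ be any function from $[\k]^{\b'}$ to the $\OD_z$ codes. Set
\begin{center}
$\Phi^*=\{s\in[\k]^\b: s\conc t\models\Phi_t$ for almost all $t\}$.
\end{center}
Then $\Phi^*$ is $\OD_z$, and for almost all $t$, the sets $(\Phi_t)^t$ and $\Phi^*$ have the same trace on $[C_0]^\b_\g$.
\end{claim}

\begin{proof}
That $\Phi^*$ is $\OD_z$ is an instance of Lemma~\ref{independence}. Traces below are taken on $[C_0]^\b_\g$. It is enough to show that the trace of $(\Phi_t)^t$ is constant almost everywhere, since the constant value must then be the trace of $\Phi^*$. We argue by induction on the ordinal represented by $t\mapsto\mathrm{rank}(\Phi_t)$. Almost all $\Phi_t$ have the same form.

Suppose they are atomic. Then $\Phi_t=(\xi,\zeta_t)$ almost everywhere, for a fixed $\xi$. If $\xi\geq\b$, then each trace is empty or all of $[C_0]^\b_\g$, and one of these holds almost everywhere. Suppose $\xi<\b$. Either $\zeta_t>\g$ almost everywhere, and then almost all traces are empty, or else $\zeta_t$ is constant almost everywhere by $\k$-completeness.

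The case of negations is immediate. Suppose then that the $\Phi_t$ are disjunctions, and let $\mathcal{D}_t$ be the set of traces of $\Psi^t$ as $\Psi$ ranges over the disjuncts of $\Phi_t$. We first show that $\mathcal{D}_t\subseteq\mathcal{T}_\g$ for almost all $t$. If not, then for almost all $t$ let $\Psi_t$ be the first disjunct such that the trace of $(\Psi_t)^t$ is not in $\mathcal{T}_\g$. By induction, this trace is almost always the trace of the $\OD_z$ set $\Psi^*$, which is a contradiction.

Since $\mathcal{T}_\g$ is small and $\mu_{\b'}$ is $\k$-complete, $\mathcal{D}_t$ is constant almost everywhere. Hence so is $\bigcup\mathcal{D}_t$, which is the trace of $(\Phi_t)^t$.
\end{proof}

For an $\OD_z$ set $Y\subseteq[\k]^{\b+\b'}$, let $Y^*$ be the $\OD_z$ set of all $s\in[\k]^\b$ such that $s\conc u\in Y$ for almost all $u$. We now have that the following two sets are in $\mu_{\b'}$.

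\medskip\noindent
(1) For each such $Y$, the set $W_Y$ of $t$ such that for all $\g<t(0)$, the sets $Y^t$ and $Y^*$ have the same trace on $[C_0]^\b_\g$.

\smallskip\noindent
(2) The set $W$ of $t$ such that for all $\g<t(0)$ and all such $Y$, the trace of $Y^t$ on $[C_0]^\b_\g$ is in $\mathcal{T}_\g$.

\medskip\noindent
Indeed, if either set were null, then by normality the least offending $\g$ would be constant almost everywhere. For (1), we contradict Claim~\ref{sections} by letting every $\Phi_t$ be the least $\OD_z$ code for $Y$. For (2), we contradict it by letting $\Phi_t$ be the least $\OD_z$ code for a set $Y$ that offends at $t$.

Let $y$ be a real from which $z$ and $C_0$ are ordinal definable. Let $C_1$ be a $\b'$-generator for $y$ such that $[C_1]^{\b'}\subseteq W$, and set $C=C_0\cap C_1$. Each $W_Y$ is $\OD_y$ and has measure one, so it contains $[C_1\setminus\eta]^{\b'}$ for some $\eta<\k$. This gives $(*)$. We get (G1) for $Y$ from $(*)$ together with (G1) for $C_0$ and $Y^*$.

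It remains to verify (G2). Fix $\g<\k$. For an $\OD_z$ set $Y\subseteq[\k]^{\b+\b'}$, $\delta\leq\g$ and $B\in\mathcal{T}_\delta$, set
\begin{center}
$h_Y(\delta,B)=\{t\in[C_1]^{\b'}_\g: t(0)>\delta$ and $Y^t\cap[C_0]^\b_\delta=B\}$.
\end{center}
This is the trace of an $\OD_y$ set. Thus the functions $h_Y$ have a common small domain and take values in the small set $\Tr^{\b'}_\g(C_1,y)$. By Lemma~\ref{small}, they form a small family.

Finally, $h_Y$ determines the trace of $Y$ on $[C]^{\b+\b'}_\g$. To see this, let $s\conc t\in[C]^{\b+\b'}_\g$ and set $\delta=\sup s$. Because $t\in W$, there is exactly one $B\in\mathcal{T}_\delta$ with $t\in h_Y(\delta,B)$, and $s\conc t\in Y$ if and only if $s\in B$.
\end{proof}

\section{Computing traces: towards limit exponents}\label{limits}

We now pass through limit ordinals. The idea is to sort sequences by their suprema. We will show that for typical $\g$, whether a sequence with supremum $\g$ satisfies an $\OD_z$ code can be read off from its proper initial segments by means of an $\OD_z$ set.

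\begin{theorem}\label{limit theorem}
Suppose $\a<\omega_1$ is a limit ordinal and every $\b$ with $1\leq\b<\a$ is generated. Then $\a$ is generated.
\end{theorem}

\begin{proof}
Fix a real $z$ and a sequence $0=\a_0<\a_1<\cdots$ cofinal in $\a$. By increasing $z$, we may assume that this sequence is $\OD_z$ and that $\a$ is countable in $\HOD_z$. Let $\b_n$ be such that $\a_n+\b_n=\a_{n+1}$. Each $\b_n$ is generated.

Let $\St=\{\emptyset\}\cup\bigcup_{n\geq 1}[\k]^{\a_n}$, and call its members \textit{stems}. For $f\in[\k]^\a$ we write $f_n$ for the stem $f\rest\a_n$. For $Y\subseteq\St$, define $QY\subseteq\St$ by declaring, for a stem $s$ of length $\a_n$,
\begin{center}
$s\in QY$ if and only if $\{t:s\conc t\in Y\}\in\mu_{\b_n}$.
\end{center}
The operator $Q$ is monotone and commutes with complements and countable unions. If $Y$ is $\OD_z$, then so is $QY$. We say $Y$ is \textit{stable} if $QY=Y$.

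Choose an $\a_1$-generator for $z$. For each $n\geq1$, choose a club as in Theorem~\ref{sums} for the pair $(\a_n,\b_n)$. Let $C$ be the intersection of all these clubs. Then $C$ is an $\a_n$-generator for $z$ for every $n\geq1$, and we have the following.

\medskip\noindent
(1) For every $\OD_z$ set $Y\subseteq\St$ there is $\eta<\k$ such that for all $f\in[C]^\a$ and all $n$ with $f(\a_n)\geq\eta$,
\begin{center}
$f_{n+1}\in Y$ if and only if $f_n\in QY$.
\end{center}

\medskip\noindent
Indeed, for $n=0$ this follows from (G1), for each $n\geq1$ it follows from $(*)$, and we take the supremum of the resulting ordinals. We call $\eta$ as in (1) a \textit{threshold} for $Y$.

Say that $Y\subseteq\St$ \textit{represents} the $\a$-code $\Phi$ \textit{at} $\g$ if for every $f\in[C]^\a$ with $\sup f=\g$, we have that for all but finitely many $n$,
\begin{center}
$f_n\in Y$ if and only if $f\models\Phi$.
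\end{center}
For the rest of this proof, ``almost all $\g$'' refers to $U$.

\begin{claim}\label{representation}
Let $\vec\Phi=(\Phi_\g:\g<\k)$ be any sequence of $\OD_z$ codes. There is a stable $\OD_z$ set $Y$ that represents $\Phi_\g$ at $\g$ for almost all $\g$.
\end{claim}

\begin{proof}
We first define a stable set $Y(\vec\Phi)$ by recursion on the ordinal represented by $\g\mapsto\mathrm{rank}(\Phi_\g)$. Almost all $\Phi_\g$ have the same form.

\medskip\noindent
\textbf{Atomic codes.} Here $\Phi_\g=(\xi,\zeta_\g)$ almost everywhere, for a fixed $\xi$. If $\zeta_\g=\zeta$ almost everywhere, set $Y(\vec\Phi)=\{s\in\St:\xi\in\dom(s)\text{ and }s(\xi)=\zeta\}$. This set is stable because almost all $t$ have all their values above $\zeta$. If there is no such $\zeta$, set $Y(\vec\Phi)=\emptyset$.

\medskip\noindent
\textbf{Negations.} If $\Phi_\g=\neg\Psi_\g$ almost everywhere, set $Y(\vec\Phi)=\St\setminus Y(\vec\Psi)$.

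\medskip\noindent
\textbf{Disjunctions.} Let $\mathcal{D}$ be the set of classes $[\vec\Psi]$ such that $\Psi_\g$ is a disjunct of $\Phi_\g$ for almost all $\g$. Set
\begin{center}
$Z=\bigcup_{[\vec\Psi]\in\mathcal{D}}Y(\vec\Psi)$ \quad and \quad $Y(\vec\Phi)=\bigcup_{k<\omega}Q^kZ$.
\end{center}
As $Z$ is a union of stable sets, $Z\subseteq QZ$. Hence the sets $Q^kZ$ increase with $k$, and their union is stable.

\medskip
The recursion does not mention $C$, and $Y(\vec\Phi)$ depends only on the class $e=[\vec\Phi]$. We therefore also write $Y(e)$. By Lemma~\ref{independence}, $Y(\vec\Phi)$ is $\OD_z$. In the last case, $\mathcal{D}$ and $Z$ are also $\OD_z$, and $\mathcal{D}$ has an $\OD_z$ wellorder.

We now show, by the same induction, that $Y=Y(\vec\Phi)$ represents $\Phi_\g$ at almost all $\g$. Negations are clear, and so are atomic codes with constant $\zeta_\g$. In the remaining atomic case, the normality of $U$ gives $\zeta_\g\geq\g$ almost everywhere. Then no $f$ with supremum $\g$ satisfies $\Phi_\g$, so $\emptyset$ represents it.

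Suppose then that the $\Phi_\g$ are disjunctions. It is enough to prove the following two statements.

\medskip\noindent
(2) For almost all $\g$, if $f\in[C]^\a$, $\sup f=\g$ and $f\models\Phi_\g$, then $f_n\in Y$ for all large $n$.

\smallskip\noindent
(3) For almost all $\g$, if $f\in[C]^\a$, $\sup f=\g$ and $f_n\in Y$ for infinitely many $n$, then $f\models\Phi_\g$.

\medskip
Suppose (2) fails. For almost all $\g$, let $\Psi_\g$ be the first disjunct of $\Phi_\g$ that is satisfied by some counterexample $f$ to (2) at $\g$. By induction, $Y(\vec\Psi)$ represents $\Psi_\g$ at almost all $\g$. Since $Y(\vec\Psi)\subseteq Z\subseteq Y$, this is a contradiction.

We turn to (3). For $s\in Z$, let $e(s)$ be the least $e\in\mathcal{D}$ such that $s\in Y(e)$. The function $s\mapsto e(s)$ is $\OD_z$. Let $B$ be the set of stems $s'$ with the following property: if $s'$ has length $\a_{n+1}$ and $s=s'\rest\a_n$ is in $Z$, then $s'\in Z$ and $e(s')\leq e(s)$. Then $B$ is $\OD_z$. Moreover $QB=\St$, because if $s\in Z$ then almost all one-block extensions of $s$ remain in the stable set $Y(e(s))$. Let $\eta<\k$ be a threshold for $B$ and for all the sets $Q^kZ$.

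For $\delta<\k$, let $E_\delta$ be the set of all $e(s)$ such that $s\in Z$, the values of $s$ lie in $C$, and $\sup s\leq\delta$. The sets $\{s\in Z:e(s)=e\}$ are $\OD_z$ and pairwise disjoint, so on each $[C]^{\a_n}_\delta$ their nonempty traces are distinct. By (G2) for the exponents $\a_n$, it follows that $E_\delta$ is small.

For $e\in\mathcal{D}$, let $A_e$ be the set of $\g$ such that $Y(e)$ represents some disjunct of $\Phi_\g$ at $\g$. By induction, $A_e\in U$. Since $U$ is $\k$-complete and normal,
\begin{center}
$A=\{\g>\eta: \g\in A_e$ for all $\delta<\g$ and all $e\in E_\delta\}\in U$.
\end{center}

Now let $\g\in A$, and let $f$ satisfy the hypothesis of (3). Pick $n$ such that $f(\a_n)\geq\eta$ and $f_n\in Y$, say $f_n\in Q^kZ$. Applying (1) to $Q^{k-1}Z,\dots,QZ,Z$ in turn, we get $f_{n+k}\in Z$. Applying (1) to $B$, we get $f_{m+1}\in B$ for all $m\geq n$. Therefore $f_m\in Z$ for all $m\geq n+k$, and the sequence $(e(f_m):m\geq n+k)$ is non-increasing.

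Let $e$ be its eventual value. Since $\sup f_m<\g$ for every $m$, we have $e\in E_\delta$ for some $\delta<\g$. Hence $\g\in A_e$, which means that $Y(e)$ represents some disjunct $\Psi$ of $\Phi_\g$ at $\g$. But $f_m\in Y(e)$ for all large $m$. Thus $f\models\Psi$, and so $f\models\Phi_\g$.
\end{proof}

We can now produce the generator. By Theorem~\ref{codes}, every $\OD_z$ set $X\subseteq[\k]^\a$ has a least $\OD_z$ code $\Phi_X$. We have the following.

\medskip\noindent
(4) For almost all $\g$, every $\OD_z$ code is represented at $\g$ by some $\OD_z$ set.

\medskip\noindent
For otherwise we could let $\Phi_\g$ be the least counterexample at $\g$, and this would contradict Claim~\ref{representation}.

Let $C'\subseteq C$ be a club of ordinals $\g$ as in (4). Let $y$ be a real from which $z$ and $C$ are ordinal definable, and let $C''$ be a $1$-generator for $y$. We claim that $D=C'\cap C''$ is an $\a$-generator for $z$. Notice that $\sup f\in D$ for every $f\in[D]^\a$.

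We verify (G1). Let $X\subseteq[\k]^\a$ be $\OD_z$. Applying Claim~\ref{representation} to a constant sequence, we get a stable $\OD_z$ set $Y$ such that the set $A_X$ of ordinals at which $Y$ represents $\Phi_X$ is in $U$. Since $A_X$ is $\OD_y$, we can choose a threshold $\eta$ for $Y$ such that $C''\setminus\eta\subseteq A_X$. Let $f\in[D\setminus\eta]^\a$. By (1) and the stability of $Y$, for every $n$ we have $f_n\in Y$ if and only if $\emptyset\in Y$. As $\sup f\in A_X$, it follows that $f\in X$ if and only if $\emptyset\in Y$. The last condition does not depend on $f$.

We verify (G2). Fix $\delta<\k$. For an $\OD_z$ set $X\subseteq[\k]^\a$, $\g\in D\cap(\delta+1)$ and $n\geq1$, let $h_X(\g,n)$ be the trace on $[C]^{\a_n}_\g$ of the least $\OD_z$ set that represents $\Phi_X$ at $\g$. Then $h_X$ determines the trace of $X$ on $[D]^\a_\delta$. The functions $h_X$ have a common small domain. Their values lie in the union of the sets $\Tr^{\a_n}_\g(C,z)$ for $n\geq1$ and $\g\leq\delta$, which is small. By Lemma~\ref{small}, $\Tr^\a_\delta(D,z)$ is small.
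\end{proof}

\section{Production of homogeneous clubs}\label{production}

\begin{proof}[Proof of Theorem~\ref{main}]
We start with clause 1. By Lemma~\ref{reflection}, we may assume $\k<\dto$. By induction, Lemma~\ref{one} and Theorems~\ref{sums} and~\ref{limit theorem} show that every nonzero countable ordinal is generated. By Lemma~\ref{measure}, $\mu_\a$ is a $\k$-complete ultrafilter. Hence $c$ is constant on a set in $\mu_\a$, and every such set contains $[C]^\a$ for some club $C$.

For clause 2, let $\k<\Theta$ be regular with $\k>\omega_1$, and let $U$ be its club ultrafilter. Call a club $\a$-\textit{homogeneous} if $c$ is constant on its $\a$-sequences. We need to choose an $\a$-homogeneous club for each of $\omega_1$ many $\a$. Countable choice handles the finite $\a$. For infinite $\a$ we choose the club from a generic enumeration of $\a$ and then remove the dependence on the enumeration.

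By clause 1, for each $\a$ there is a real $y$ such that some $\OD_y$ club is $\a$-homogeneous. By the Coding Lemma and $\boldsymbol{\Sigma}^1_2$ uniformization, there is a function $w\mapsto y_w$, defined on the wellorders of $\omega$, such that some $\OD_{y_w}$ club is $\a$-homogeneous when $w$ has order type $\a$.

Fix an infinite $\a<\omega_1$, and consider the Polish space of bijections $g:\omega\rightarrow\a$. Each $g$ induces a wellorder $w$ of $\omega$. Let $C_g$ be the least $\OD_{y_w}$ club that is $\a$-homogeneous. Set
\begin{center}
$C^\a=\{\g<\k:\g\in C_g$ for comeager many $g\}$.
\end{center}
Any countable subset of $C^\a$ is contained in some $C_g$. Hence $c$ is constant on $[C^\a]^\a$.

We claim that $C^\a\in U$. Suppose not. Every subset of our space has the Baire property, and $U$ is countably complete. So there are $A\in U$ and a nonempty basic open set $O$ such that for every $\g\in A$, the set $\{g\in O:\g\in C_g\}$ is meager. Under $\AD$, a wellordered union of meager sets is meager. Thus there is $g\in O$ with $C_g\cap A=\emptyset$, contradicting $C_g\in U$.

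The sequence $(C^\a:\omega\leq\a<\omega_1)$ is defined from the one function $w\mapsto y_w$. Since $\omega_1<\k$, its intersection is in $U$, and so is its intersection with the clubs chosen for the finite exponents. Any club contained in the resulting set is as required.
\end{proof}

\section{Concluding remarks}

Our results say nothing about uncountable exponents, and some restriction on the exponent is necessary. Martin and Paris showed that $\omega_2\rightarrow(\omega_2)^\a$ holds for all $\a<\omega_2$ but fails for $\a=\omega_2$ (see \cite{Kl77}). The first case that we cannot decide is the following.

\begin{question}\label{omega one}
Assume $\AD+V=L(\bR)$. Does every uncountable regular $\k<\Theta$ satisfy $\k\rightarrow(\k)^{\omega_1}$?
\end{question}

Countability was used in two essential ways. First, Theorem~\ref{codes} concerns countable sequences only. Second, in Claim~\ref{representation} we took a limit along a normal measure that concentrates on the suprema of our sequences. For exponent $\omega_1$ one would need a replacement for clause 1 of Theorem~\ref{steel} at cofinality $\omega_1$. This suggests a test question for Question~\ref{omega one}.

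\begin{question}
Assume $\AD+V=L(\bR)$, and let $\k$ be a regular cardinal with $\omega_1<\k<\Theta$. Do the unbounded subsets of $\k$ that are closed under suprema of increasing $\omega_1$-sequences generate an ultrafilter?
\end{question}

\end{document}
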